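# Cantor Julia sets of positive area and wild attractors of non-renormalizable polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Julia set of a polynomial can be a Cantor set of positive area. We also prove that for every large $d$ there is a non-renormalizable polynomial $z^d+c$, with only repelling cycles, whose Julia set has positive area. In both cases the area can be made at least $\pi-d^{-1/4}$, and almost every orbit in the Julia set converges to a minimal Cantor set. Thus the zero-area theorems of McMullen, Lyubich and Shishikura fail in high degree.

## 1. Introduction

Milnor [Mi] asked whether a unimodal map can have a *wild attractor*: a Cantor set attracting almost every orbit of an interval on which the map is topologically transitive. Lyubich proved that this is impossible for $S$-unimodal maps with a quadratic critical point, because the geometry of the tower of generalized renormalizations decays ([L2], completed in [L3]). Bruin, Keller, Nowicki and van Strien [BKNS] proved that it is possible for large critical order.

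The complex form of the question is whether a non-renormalizable polynomial with only repelling cycles can have a Julia set of positive area. The best previous results are as follows.

* **Zero area in low degree.** Cantor Julia sets of cubic polynomials have zero area (McMullen, in [BH]). So do Julia sets of quadratic polynomials that are at most finitely renormalizable and have no irrationally indifferent cycle (Lyubich [L1], Shishikura [Sh]).
* **High degree.** Nowicki and van Strien [NS] announced positive area for real Fibonacci polynomials of high degree, and suggested Cantor examples too. Buff found a gap in the argument, and it has not been repaired. In degree four the Fibonacci Julia set has zero area (Zhang [Z], computer-assisted).
* **Known examples of positive area.** The polynomial examples of Buff–Chéritat [BC], Avila–Lyubich [AL], Dudko–Lyubich [DL] and Qiao–Qu [QQ] have an irrationally indifferent cycle or are infinitely renormalizable. They rest on perturbations of Siegel discs, as do Yang's rational examples [Y2]; see the discussion in [Li].
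* **Cantor Julia sets.** Yang [Y1] constructed Cantor Julia sets of Hausdorff dimension two. He raised the problem of positive area, remarking that such sets may not exist. They do exist in non-autonomous iteration [P].

We call $f(z)=z^d+c$ *renormalizable* if some iterate $f^k$, $k\ge2$, has a polynomial-like restriction of degree $d$ around $0$ with connected filled Julia set.

**Theorem A.** *For every sufficiently large integer $d$ there is $c\in\mathbb C$ such that $f(z)=z^d+c$ is not renormalizable, all its cycles in $\mathbb C$ are repelling, $J(f)$ is connected and locally connected, and*
$$\operatorname{area}J(f)\ge \pi-d^{-1/4}.$$

The filled Julia set of a monic polynomial has capacity one, hence area at most $\pi$. So these Julia sets have asymptotically the largest possible area.

**Theorem B.** *For every sufficiently large integer $d$ there is $c\in\mathbb C$ such that the Julia set of*
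$$f(z)=z^d-\tfrac1{100}z^{2d}+c$$
*is a Cantor set of area at least $\pi-d^{-1/4}$. Moreover, polynomials with a Cantor Julia set of positive area exist in every sufficiently large degree.*

**Theorem C.** *For the maps $f$ constructed in Theorems A and B, the set $\omega(0)$ is a minimal Cantor set, and $\omega(z)=\omega(0)$ for almost every $z\in J(f)$. For a residual set of $z\in J(f)$ we have $\omega(z)=J(f)\ne\omega(0)$.*

Our parameters are not real, so we do not settle the question for real Fibonacci polynomials. We also do not estimate the least possible degree.

### The idea

We build a tower of two-branch generalized renormalizations in the sense of [L1, LM]. Their ranges are round discs $V_j$ whose radii shrink very slowly. The new ingredient is the choice of the *arguments* of the successive critical values.

At half of the levels the argument is chosen to keep the next univalent preimage of the disc large. At the other levels it runs through the dyadic angles. This forces inverse branches to be unobstructed in all but a few directions.

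As a result, an orbit that moves away from $0$ by a factor $1+d^{-1/2+o(1)}$ passes near large univalent copies of a much smaller disc about $0$. This produces a strong drift towards the critical point. The drift picture goes back to [BKNS, NS], and the final packing argument is in the spirit of mean porosity [KR].

### Conventions and tools

Throughout, $d$ is large and
$$L=\log d,\qquad \mu=L^3/d,\qquad \zeta=e^{2\pi i/d}.$$
The constants $C$, and those implicit in $O,\lesssim,\asymp$, are absolute and may change from line to line. A factor $d^{O(1)}$ lies between $d^{-C}$ and $d^C$. We write $\mathbb D(r)=B(0,r)$, and $|X|$ for the area of a planar set or the length of an interval.

We use Koebe's theorems freely, in particular in two forms. Let $\phi$ be univalent on $\mathbb D(R)$ and let $|z|,|z'|\le R(1-d^{-2})$.

* **(K1)** $|\phi'(z)|=d^{O(1)}|\phi'(0)|$ and $|\phi(z)-\phi(z')|=d^{O(1)}|\phi'(0)||z-z'|$.
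* **(K2)** If $\phi$ has no zero, then $|\phi'(z)/\phi(z)|\le 4/(R-|z|)$. Hence $\log\phi(z)-\log\phi(0)=O(L)$.

We also use two standard consequences of Beurling's projection theorem and Hall's lemma [GM].

* **(H1)** Let $G\neq\mathbb C$ be simply connected, $x\in G$ and $\varrho=\operatorname{dist}(x,\partial G)$. A subset of $\partial G$ of harmonic measure at least $\varepsilon$ from $x$ has diameter $\gtrsim\varepsilon^2\varrho$ and distance $\lesssim\varepsilon^{-2}\varrho$ from $x$.
* **(H2)** Brownian motion from $0$ hits a continuum $Z\subset\mathbb D(1)$ before leaving $\mathbb D(1)$ with probability $\gtrsim\operatorname{diam}Z$.

## 2. Construction of the tower

For $a\neq0$ put
$$V(a)=\mathbb D(|a|e^{\mu/2}),\qquad V^+(a)=\mathbb D(|a|e^{3\mu/4}),$$
$$B(a)=B(a,\mu|a|/10),\qquad B^-(a)=\overline{B(a,\mu|a|/L)}.$$
Cauchy's estimate and the gradient estimate for harmonic functions give the following.

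* **(P1)** A holomorphic map $\Phi:B(a)\to B^-(a)$ is $\frac12$-Lipschitz on $B^-(a)$. It has a unique fixed point, which lies within $2|\Phi(v)-v|$ of any $v\in B^-(a)$ and depends holomorphically on parameters.
* **(P2)** Let $G$ be holomorphic and zero-free on $B(a)$, and let $\log|G|$ oscillate by at most $L^5$. If $v,v'\in B^-(a)$ and $|v-v'|\le d^{-3}|a|$, then $|\log G(v)-\log G(v')|\le1/d$.

**Definition.** A *family at $a$ with inner radius $\rho$*, where $\mu\le\log(|a|/\rho)\le3\mu$, is a pair of univalent maps $\psi_v,h_v:V^+(a)\to\mathbb C$, depending holomorphically on $v\in B(a)$, such that

* **(F1)** $\psi_v(v)=0$ and $\frac12\rho^d\le|a\psi_v'(0)|\le2\rho^d$;
* **(F2)** $h_v(V^+(a))\subset B^-(a)$ and $|h_v'(0)|\ge d^{-3}$.

The two branches of the associated dynamical system will be $z\mapsto\psi_v^{-1}(z^d)$ and $h_v^{-1}$. The parameter $v$ is the critical value.

Fix a power of two $q=2^{\ell_0}\in[L^2,2L^2)$.

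**Lemma 2.1.** *Let $\phi$ be univalent on $\mathbb D(1)$, with $\phi(0)=0$ and $\phi'(0)=1$, and let $\frac12\le r\le1-1/d$. Then $|\phi(rw)|\lesssim1$ for some $q$-th root of unity $w$.*

*Proof.* Write $\log(\phi(z)/z)=\sum_{n\ge1}c_nz^n$. By univalence and (K1),
$$\int_{1/2<|z|<\sqrt r}|\phi'/\phi|^2\le\int_{d^{-C}<|w|<d^C}|w|^{-2}\lesssim L.$$
So $\pi\sum n|c_n|^2r^n=\int_{\mathbb D(\sqrt r)}|\phi'/\phi-1/z|^2\lesssim L$. The average of $\log|\phi(rw)/r|$ over the $q$-th roots of unity is $\operatorname{Re}\sum_{q\mid n}c_nr^n$. By Cauchy–Schwarz its square is at most
$$CL\sum_{q\mid n}\frac{r^n}{n}=\frac{CL}{q}\log\frac1{1-r^q}\lesssim\frac{L^2}q\le1.\qquad\square$$

**Lemma 2.2 (renormalization).** *Let $(\psi_v,h_v)$ be a family at $a$ with inner radius $\rho$, and let $|a'|=\rho$. There are a power of two $b\ge2$, a holomorphic map $\nu:B(a')\to B^-(a)$, and a family $(\tilde\psi_u,\tilde h_u)$ at $a'$ such that*
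$$\tilde\psi_u=\psi_{\nu(u)}\circ h_{\nu(u)}^{\circ b},\qquad \tilde h_u(z)^d=\psi_{\nu(u)}(z).$$
*For a suitable choice of $\arg a'\in\frac{2\pi}q\mathbb Z$ we have in addition*
$$|\tilde\psi_u(0)|\lesssim\rho\,|\tilde\psi_u'(0)|\qquad(u\in B(a')).\tag{2.1}$$

*Proof.* By (F2), Cauchy's estimate and (K1), we have $d^{-C}\le|h_v'|\le C/L<1/e$ on $V(a)$. Let $v_*$ be the fixed point of $v\mapsto h_v(v)$, and let $\lambda=h_{v_*}'(v_*)$. Choose a power of two $b$ with
$$1.2L^3\le b\log(1/|\lambda|)\le2.4L^3.$$
Then $L^2\lesssim b\lesssim L^3$. For $u\in V(a)$ let $\nu(u)$ be the fixed point of $v\mapsto h_v^{\circ b}(u)$. By (P1),
$$|\nu(u)-v_*|\le2|h_{v_*}^{\circ b}(u)-v_*|\le5e^{-b}|a|\le d^{-3}|a|.$$
So (P2) applies to the pair $\nu(u),v_*$.

*The map $\tilde\psi_u$.* Put $\Psi_v=\psi_v\circ h_v^{\circ b}$, which is univalent on $V^+(a)$, and $\tilde\psi_u=\Psi_{\nu(u)}$. Then $\tilde\psi_u(u)=0$.

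On $B^-(a)$ we have $|h_v''/h_v'|\lesssim1/(\mu|a|)$, and the points $h_{v_*}^{\circ i}(0)\in B^-(a)$, $i\ge1$, converge geometrically to $v_*$. Hence $|a\Psi_{v_*}'(0)|=d^{O(1)}\rho^d|\lambda|^b$. Define $\rho'$ by $(\rho')^d=\rho|\Psi_{v_*}'(0)|$. The choice of $b$ gives $\mu\le\log(\rho/\rho')\le3\mu$. The function $\log|\Psi_v'(0)|$ oscillates by $O(bL)=O(L^4)$, so (P2) gives (F1) with inner radius $\rho'$.

*The map $\tilde h_u$.* The map $\psi_v$ has no zero in $\mathbb D(|a|(1-\mu/10))$, while $V^+(a')\subset\mathbb D(|a|e^{-\mu/4})$. Also $|\psi_v(0)|=d^{O(1)}\rho^d$ by (K1). Take the holomorphic $d$-th root of $\psi_v(z)$ whose argument at $(v,z)=(v_*,0)$ is within $\pi/d$ of $\arg a'$. Let $\tilde h_u(z)$ be its value at $v=\nu(u)$.

By (K2) and (P2), $\tilde h_u=a'(1+O(L/d))$ on $V^+(a')$. These values lie in $B^-(a')$, because $\mu/L=L^2/d$. Further,
$$|\tilde h_u'(0)|=\frac{|\tilde h_u(0)|}{d}\,\frac{|\psi_{\nu(u)}'(0)|}{|\psi_{\nu(u)}(0)|}.\tag{2.2}$$
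The growth theorem gives $|\psi_v(0)|=|\psi_v(v)-\psi_v(0)|\lesssim\mu^{-2}|a\psi_v'(0)|$. So (2.2) is $\gtrsim\mu^2/d=L^6d^{-3}$, which proves (F2).

*The direction.* The univalent map $\phi=\Psi_{v_*}-\Psi_{v_*}(0)$ does not depend on $\arg a'$. Lemma 2.1 gives $\arg a'\in\frac{2\pi}q\mathbb Z$ with $|\phi(a')|\lesssim\rho|\phi'(0)|$. Applying (K2) on $B(a',\mu\rho)$, we get $|\phi(u)|\lesssim\rho|\phi'(0)|$ for $u\in B(a')$. Now apply (P2) to
$$G(v)=\frac{\Psi_v(u)-\Psi_v(0)}{u\Psi_v'(0)},$$
whose modulus is $d^{O(1)}$ by (K1). This gives $|G(\nu(u))|\lesssim1$, which is (2.1). $\square$

We treat the polynomials of Theorems A and B together. Write $f_c(z)=A(z^d)+c$, where $A(w)=w$ or $A(w)=w-w^2/100$. Let $A_0,A_1$ be inverse branches of $A$ on $\mathbb D(25)$. In the first case both are the identity. In the second, $A_0(0)=0$ and $A_1(0)=100$. Put $k_0=\lceil2L^2\rceil$.

**Lemma 2.3 (the initial family).** *There are a family $(\psi_v,h_v)$ at a point $a=1-O(\mu)$ and parameters $c=c(v)\in B^-(-1)$ such that*
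$$f_c^{2k_0+1}(z)=\psi_v^{-1}(z^d)\ \text{ whenever } z^d\in\psi_v(V^+(a)),\qquad f_c^{k_0}\circ h_v=\mathrm{id}.$$
*In the second case $|c|^d>50$.*

*Proof.* For $c\in B(-1)$ let $\eta_c(z)$ be the principal $d$-th root of $A_1(z-c)$ on the domain $G=\{|z|<2,\ \operatorname{Re}z>-1+\mu/5\}$. This is a univalent inverse branch of $f_c$. Its values are $1+O(L/d)$, and $|\eta_c'|\asymp1/d$ at $0$ and on $B(1,\frac12)$. Therefore
$$\Theta_{c,k}=\zeta^{\lfloor d/2\rfloor}\eta_c^{\circ k}:G\to B^-(-1)$$
is an inverse branch of $f_c^k$, and $\log|\Theta_{c,k}'(0)|=-kL+O(k)$.

For $v\in\mathbb D(e^{-\mu/2})$ let $c(v)$ be the fixed point of $c\mapsto\Theta_{c,2k_0}(v)$, and put $c_*=c(0)$. Note that $c(v)^d$ is a value of $A_1$, which gives the last assertion. By (P1), $|c(v)-c_*|\le d^{-3}$. By (P2),
$$\Theta'_{c(v),k}(0)=(1+O(1/d))\,\Theta'_{c_*,k}(0)\qquad(k\le2k_0).$$
Define $a,\rho>0$ by $a^d=|\Theta'_{c_*,k_0-1}(0)|$ and $\rho^d=a|\Theta'_{c_*,2k_0}(0)|$. Then $\log a=-(2+o(1))\mu$ and $\log\rho=-(4+o(1))\mu$. In particular $V^+(a)\subset\mathbb D(e^{-\mu})$.

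With $c=c(v)$, define two univalent maps on $G$:
$$\psi_v=A_0\circ(\Theta_{c,2k_0}-c),\qquad\phi_v=A_0\circ(\Theta_{c,k_0-1}-c).$$
The first satisfies (F1). The second vanishes only at $\eta_c^{\circ(k_0+1)}(v)=1+O(L/d)$. So Koebe's theorem gives $|\phi_v(0)|\asymp|\phi_v'(0)|\asymp a^d$ for all $v\in\mathbb D(e^{-\mu/2})$. Consequently $\log\phi_v(0)$ varies by $O(1)$ over $v\in B(a)$.

By (K2), a suitable holomorphic $d$-th root $h_v$ of $\phi_v$ equals $a(1+O(L/d))$ on $V^+(a)$. It satisfies $|h_v'(0)|\asymp1/d$, so (F2) holds. The two identities follow from the definitions. $\square$

### The choice of directions

Choose $\ell_1$ with $2^{\ell_1}\in[\mu^{-1/2},2\mu^{-1/2})$. List the angles $2\pi p2^{-\ell}\in(0,2\pi)$, with $p$ odd and $\ell_0<\ell\le\ell_1$, *in order of non-decreasing $\ell$*. Call them $\alpha_1,\dots,\alpha_{N/4}$. This defines $N$, and
$$3\sqrt\mu\le N\mu\le8\sqrt\mu.$$

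Start from the family of Lemma 2.3, at $a_0=a$. Apply Lemma 2.2 repeatedly to get families at $a_1,a_2,\dots$, with the following directions.

* If $j\equiv4t-2$ or $4t-1\pmod N$, where $1\le t\le N/4$, take $\arg a_j=\alpha_t$.
* If $j\equiv0$ or $1\pmod4$, take $\arg a_j\in\frac{2\pi}q\mathbb Z$ so that (2.1) holds.

Write $r_j=|a_j|$, $V_j=V(a_j)$, and similarly $V_j^+,B_j,B_j^-$. Let $\nu_j:B_{j+1}\to B_j^-$ be the maps from Lemma 2.2. By compactness there are $v_j\in B_j^-$ with $v_j=\nu_j(v_{j+1})$ for all $j\geq0$.

**From now on we fix these parameters and put $f=f_{c(v_0)}$.** We obtain univalent maps $\psi_j,h_j$ on $V_j^+$, and powers of two $b_j\ge2$, with
$$\psi_j(v_j)=0,\qquad\psi_{j+1}=\psi_j\circ h_j^{\circ b_j},\qquad h_{j+1}(z)^d=\psi_j(z).\tag{2.3}$$
Note that $\psi_{j+1}$ is univalent on the larger disc $V_j^+$. By (2.1) and (2.2),
$$|h_j'(0)|\gtrsim1/d\qquad\text{if } j\equiv2\pmod4.\tag{2.4}$$

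## 3. Dynamics of the tower

Put
$$W_j=h_j(V_j),\qquad U_j=\{z:z^d\in\psi_j(V_j)\},\qquad g_j(z)=\psi_j^{-1}(z^d).$$
The map $g_j:U_j\to V_j$ is proper of degree $d$, and $g_j(0)=v_j$. By (F1) and (K1),
$$\mathbb D(r_{j+1}e^{-CL/d})\subset U_j\subset\mathbb D(r_{j+1}e^{CL/d}).\tag{3.1}$$
So $V_{j+2}\subset U_j\Subset V_{j+1}$, whereas $W_j\subset B_j^-\subset V_j\setminus\overline{V_{j+1}}$. By (2.3), $U_{j+1}\cup W_{j+1}\subset U_j$.

Define $F_j:U_j\cup W_j\to V_j$ to be $g_j$ on $U_j$ and $h_j^{-1}$ on $W_j$. Let $F=F_0$. By Lemma 2.3, both branches of $F$ are iterates of $f$. Let $K_F$ be the set of points at which all iterates of $F$ are defined, and let $E=V_0\setminus K_F$. Define
$$S_{-1}=S_0=1,\qquad S_{j+1}=S_j+b_jS_{j-1}.$$
Finally, let $\Gamma_j$ be the circle $|z|=r_je^{\mu/4}$, and let $W_j'\subset W_j$ be the closed Jordan domain bounded by $h_j(\Gamma_j)$.

**Lemma 3.1.**

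*(a) $F_j=F^{S_j}$ on $U_j$, and $F_j=F^{S_{j-1}}$ on $W_j$. The intermediate iterates lie in $W_0\cup\dots\cup W_{j-1}$. In particular, $F_j$ is a restriction of the first return map to $V_j$.*

*(b) $0\in K_F$, and the closure $P$ of its $F$-orbit lies in $\{0\}\cup\bigcup_jW_j'$.*

*(c) $P$ is totally disconnected, and the orbit of every point of $P$ accumulates at $0$.*

*Proof.* (a) By (2.3), $F_{j+1}=g_j$ on $W_{j+1}$, and $F_{j+1}=(h_j^{-1})^{\circ b_j}\circ g_j$ on $U_{j+1}$. The claim follows by induction.

(b) Since $0\in U_j$ for all $j$ and $S_j\to\infty$, part (a) shows that all points $F^k(0)$, $k\ge1$, are defined and lie in $\bigcup W_i$. If such a point lies in $W_j$, its image under $h_j^{-1}$ lies in $\bigcup_{i\ge j}W_i$, hence inside $\Gamma_j$.

(c) The visits of the critical orbit to $V_j$ form the $F_j$-orbit of $0$. By the formulas in (a), they lie in the discs $h_j^{\circ p}(V_{j+1})$, $0\le p\le b_j$. These discs have disjoint closures, and each is surrounded in $V_j$ by an annulus of modulus $\gtrsim\mu$. By induction, $P$ is covered by the finitely many disjoint closed discs
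$$h_0^{\circ p_0}\circ\dots\circ h_{j-1}^{\circ p_{j-1}}(\overline{V_j}),\qquad 0\le p_i\le b_i.$$
Their diameters tend to zero as $j\to\infty$, by Grötzsch's inequality. Both assertions follow. $\square$

A *branch of order $k$* is a holomorphic right inverse of $F^k$ on a subdomain of $V_0$, or a germ of one. Branches are univalent. The map $F^k:F^{-k}(V_0)\to V_0$ is proper and its critical values lie in $P$. So branches continue analytically along every path in $V_0\setminus P$.

A branch $\chi$ of order $k$, defined inside $V_j$, *begins with $h_j$* if $k\ge S_{j-1}$ and $F^{k-S_{j-1}}\circ\chi=h_j$. This property persists under continuation within $V_j$.

**Lemma 3.2.** *Let $j\ge1$.*

*(a) Every inverse branch of $g_j$ begins with $h_{j-1}$. In particular, $h_{j+1}$ does.*

*(b) If $n>j$ and $n-j$ is odd, no branch begins with both $h_j$ and $h_n$.*

*(c) If a germ of a branch at a point of $V_j$ does not extend to $V_j$, then it begins with $h_j$ or with $h_{j-1}$.*

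*Proof.* Part (a) follows from $g_j=(h_{j-1}^{-1})^{\circ b_{j-1}}\circ g_{j-1}$.

(b) By (a) we may assume $n=j+1$. Then $F^{S_j-S_{j-1}}(W_{j+1})$ would meet $W_j$. Since $W_{j+1}\subset U_j$ and $0<S_j-S_{j-1}<S_j$, this contradicts Lemma 3.1(a).

(c) Let $\chi$ be the germ, at the point $z$, and let $k$ be its order. Let $\Omega_p$ be the component of $F^{-p}(V_j)$ containing $F^{k-p}(\chi(z))$. Since $\chi$ does not extend, $0\in\Omega_p$ for some $1\le p\le k$.

Let $p-p'\ge0$ be the last time before $p$ at which the critical orbit is in $V_j$. At that time it lies in $U_j\cup W_j$, and $p'$ is its first return time to $V_j$. Since $F_j$ is proper on $U_j$ and on $W_j$, Lemma 3.1(a) shows that either $\Omega_{p'}=W_j$ with $p'=S_{j-1}$, or $\Omega_{p'}=U_j$ with $p'=S_j$. In the first case $\chi$ begins with $h_j$. In the second it begins with $h_{j-1}$, by (a). $\square$

## 4. A branch is obstructed in few directions

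Let $m$ be a positive multiple of $N$, and let $j\in\{m,m+1\}$. We consider the following property of a branch $\chi$ on a domain $X$:

> $(\star_m)$ Either $X\cap V_{m+N}=\emptyset$, or the restriction of $\chi$ to $X\cap V_{m+N}$ extends to a branch on $V_{m+N}$.

Use coordinates $(t,u)\in\mathbb R^2$ given by $z=r_je^{\mu/4-u+it}$, so that $u=0$ corresponds to $\Gamma_j$. The annulus $|u|<\mu/8$ misses $P$. Thus a germ of a branch at a point $(t,0)$ continues to the whole strip $\mathbb R\times(-\mu/8,\mu/8)$, though not necessarily periodically in $t$.

A *dyadic interval of generation $\ell$* is an interval $I=[2\pi p2^{-\ell},2\pi(p+1)2^{-\ell}]$ with $p\in\mathbb Z$. Let $I^\circ$ be the open interval obtained by removing length $\mu/10$ from each end. Let $X(I)\subset V_j$ be the domain with coordinates $I^\circ\times(-\mu/8,|I|/10)$.

**Lemma 4.1.** *Let $\chi$ be a branch continued to the strip, and suppose that it begins with $h_j$. Every interval of length $2\pi$ is covered by $O(L^3)$ dyadic intervals $I$, of generations between $\ell_0$ and $\ell_1$, such that $\chi$ continues from the part of the strip over $I^\circ$ to a branch on $X(I)$ satisfying $(\star_m)$.*

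*Proof.* The disc $B_n^-$ has angular width $O(\mu/L)$. So it meets the sector over $I^\circ$ only if $\arg a_n$ is interior to $I$ modulo $2\pi$.

Let $I$ have generation $\ell$, where $\ell_0\le\ell<\ell_1$, and let $I_\pm$ be its halves. Its midpoint is some $\alpha_t$ modulo $2\pi$. Put $i=m+4t-2$. By the ordering of the angles, the only points among $a_j,\dots,a_{i+1}$ with argument interior to $I$ are $a_i$ and $a_{i+1}$, and their argument is the midpoint. Hence $\chi$ continues radially inwards over $I^\circ$ as far as $\Gamma_i$, and over each $I_\pm^\circ$ as far as $\Gamma_{i+2}$. This gives two germs $\chi_\pm$ in $V_{i+2}$.

*Claim: at least one of $\chi_\pm$ extends to $V_{i+2}$.*

Suppose not. Both germs begin with $h_j$. By Lemma 3.2(b) and (c), both begin with $h_{n+1}$, where $n\in\{i,i+1\}$ is determined by $n+1\equiv j\pmod2$.

Consider the following loop in $V_i$. Go radially outwards over $I_-^\circ$ from $\Gamma_{i+2}$ to $\Gamma_i$, along $\Gamma_i$ over $I^\circ$, radially inwards over $I_+^\circ$, and back along $\Gamma_{i+2}$. Along the first three sides $\chi_-$ continues to $\chi_+$. Composing with the appropriate iterate of $F$, we see that $h_{n+1}$ continues to $h_{n+1}$. The fourth side lies in the domain of $h_{n+1}$. So $h_{n+1}$ has trivial monodromy along the loop.

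But $h_{n+1}$ is a $d$-th root of $\psi_n$, which is univalent on $V_i$, and the loop winds once around the zero $v_n$ of $\psi_n$. This contradiction proves the claim.

Since $V_{i+2}\supset V_{m+N}$, a half of $I$ for which the germ extends has the required property. Keep that half and subdivide the other. Starting from at most $q+1$ intervals of generation $\ell_0$, we stop at generation $\ell_1$, with $O(q\ell_1)=O(L^3)$ intervals in total.

It remains to treat an interval $I$ of generation $\ell_1$. No $\arg a_n$ is interior to it, so $X(I)\cap P=\emptyset$. Also $|I|/10\le\sqrt\mu<(N-2)\mu$, so $X(I)\cap V_{m+N}=\emptyset$. $\square$

## 5. The geometry near an escaping point

Fix $x\in E\cap V_n$. For $m\le n$, iterate $F_m$ from $x$ until the orbit reaches a point
$$y_m=F^{\tau_m}(x)\in V_m\setminus(U_m\cup W_m).$$
This happens because $x\notin K_F$. Each $F_{m+1}$ is composed of iterates of $F_m$, so $\tau_m\ge\tau_{m+1}$. The orbit of $x$ never hits $0$, so we may put
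$$\lambda_m=r_m/|(F^{\tau_m})'(x)|.$$

In the rest of this section, $m\le n$ is a positive multiple of $N$. The point $y_m$ lies in none of the $W_i$, and $|y_m|\ge r_{m+1}e^{-CL/d}$ by (3.1). By (F2) and Koebe's theorem, $W_i$ contains the $d^{-C}r_i$-neighbourhood of $W_i'$. Hence
$$\operatorname{dist}\Big(y_m,\ \{0\}\cup\bigcup_iW_i'\Big)\ge d^{-C}r_m.\tag{5.1}$$

**Lemma 5.1.** *For each such $m$ there are a disc $\Delta=B(z,\delta)$ and a branch $\chi$ on $\Delta$ such that, with $s=\delta|\chi'(z)|$,*
$$z\in V_m,\qquad\mu|z|\lesssim\delta\le|z|/10,\qquad|\chi(z)-x|\le L^Cs,\qquad s=d^{O(1)}\lambda_m.$$
*Moreover, one of the following holds.*

* *Type I: $\Delta\cap V_{m+2}=\emptyset$.*
* *Type II: $\chi$ begins with $h_m$ or $h_{m+1}$, and satisfies $(\star_m)$ on $\Delta$.*

*Proof.* Write $y=y_m$. Let $\xi$ be the germ of the branch of order $\tau_m$ with $\xi(y)=x$.

If $|y-a_j|\ge\mu r_j/100$ for both $j=m$ and $j=m+1$, then $\Delta=B(y,\mu|y|/1000)$ misses $P$ and $V_{m+2}$. Taking $\chi=\xi$ gives type I. So suppose that $|y-a_j|<\mu r_j/100$ for some $j\in\{m,m+1\}$.

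*Step 1: the diameter $D$ of $W_j'$ is $\gtrsim r_j/d$.*

Let $w=a_{j-1}r_j/r_{j-1}$. The points $w$ and $v_{j-1}$ are at distance $\asymp\mu r_j$ from each other and from $\partial V_{j-1}^+$. Koebe's theorem gives $|\psi_{j-1}(w)|\asymp\mu r_j|\psi_{j-1}'(w)|$, so $|h_j'(w)|\asymp1/(\mu d)$. Now apply the one-quarter theorem to $h_j$ on $B(w,\mu r_j/4)$.

*Step 2: $\partial W_j'$ is visible from $y$.*

Let $w_0$ be a point of $W_j'$ farthest from $y$, and put $R=|w_0-y|$. Then $D/2\le R\le\mu r_j/50$. So $R/D\lesssim L^3$ and $B(y,3R)\subset B_j$. Let $\Sigma$ be the ray from $w_0$ pointing directly away from $y$. The domain
$$\Omega=B_j\setminus(W_j'\cup\Sigma)$$
is simply connected, contains $y$, and misses $P$.

We claim that $\partial W_j'$ has harmonic measure at least $L^{-C}$ in $\Omega$, seen from $y$. Choose a subcontinuum $Z$ of $W_j'$ that lies in the annulus $D/4\le|z-w_0|\le D/2$ and joins its boundary circles. It lies in $\overline{B(y,R)}$, so all its points are at distance $\asymp D$ from the boundary of $\Omega'=B(y,3R)\setminus\Sigma$. In the hyperbolic metric of $\Omega'$, therefore, $Z$ has diameter $\asymp1$ and distance $O(\log L)$ from $y$.

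A Riemann map of $\Omega'$ sending $y$ to $0$ thus sends $Z$ to a continuum of diameter at least $L^{-C}$. By (H2), Brownian motion from $y$ hits $Z$ before leaving $\Omega'$ with probability at least $L^{-C}$. Such a path leaves $\Omega$ through $\partial W_j'$. This proves the claim.

The germ $\xi$ extends to $\Omega$. By Koebe's theorem and (5.1),
$$\varrho:=\operatorname{dist}(x,\partial\xi(\Omega))=d^{O(1)}\lambda_m.$$

*Step 3: an arc with large image.*

Since $\Gamma_j$ misses $P$, so does $\partial W_j'$. Hence $\xi$ continues across the open arc $\partial W_j'\setminus\{w_0\}$. This arc is the $h_j$-image of the points with coordinates $(t,0)$, $t_0<t<t_0+2\pi$, for some $t_0$. Along these points $\chi=\xi\circ h_j$ is a branch beginning with $h_j$. Apply Lemma 4.1 to it.

Cut each of the resulting intervals $I$ into two end pieces of length $\mu$ and a middle piece. To the middle piece associate the domain $X=X(I)$. To an end piece associate its $\mu/8$-neighbourhood $X$ in the strip. In both cases $\chi$ is a branch on $X$ satisfying $(\star_m)$.

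Write $\delta(z)=\operatorname{dist}(z,\partial X)$. Any two points of a piece can be joined by a path in $X$ along which
$$\delta(z)\gtrsim\mu|z|,\qquad\int\frac{|dz|}{\delta(z)}\lesssim L.\tag{5.2}$$
For an end piece, use the piece itself. For a middle piece, use the two-segment path with slopes $\pm1/20$ in the half-plane $u\ge0$.

There are $O(L^3)$ pieces. By Step 2, for one of them the corresponding arc of $\partial W_j'\setminus\{w_0\}$ has harmonic measure at least $L^{-C}$. Apply (H1) in $\xi(\Omega)$. It gives points $z_1,z_2$ of this piece with
$$|\chi(z_1)-x|\le L^C\varrho,\qquad|\chi(z_2)-\chi(z_1)|\ge\varrho':=L^{-C}\varrho.$$

*Step 4: the disc.*

Follow the path from $z_1$ to $z_2$ until $|\chi-\chi(z_1)|$ first equals $\varrho'$. By (5.2), some point $z$ on this part of the path satisfies $\delta(z)|\chi'(z)|\gtrsim\varrho'/L$. Put $\Delta=B(z,\delta(z))$. Then
$$s\ge L^{-C}\varrho,\qquad|\chi(z)-x|\le L^C\varrho.$$
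Since $F^{\tau_m}(\chi(\Delta))=h_j(\Delta)\subset W_j$ and $y\notin W_j$, we have $x\notin\chi(\Delta)$. So $s\le4|\chi(z)-x|\le L^C\varrho$. Finally, $\delta(z)\le|z|/10$ because $X$ has angular width $O(1/q)$. This gives type II. $\square$

We denote these objects by $\Delta_m,z_m,\delta_m,\chi_m,s_m$. The next lemma shows that distant levels give different scales.

**Lemma 5.2.**

*(a) $s_m\le d^Cr_n$, and $s_{m'}\le d^Cs_m$ whenever $m'<m$.*

*(b) For every $s>0$, at most $L^C$ indices $m$ satisfy $s\le s_m\le2s$.*

*Proof.* (a) By (5.1), the branch of order $\tau_{m'}-\tau_m$ sending $y_{m'}$ to $y_m$ is defined on a disc $B(y_{m'},d^{-C}r_{m'})$ that misses $P$. It therefore omits $0$. The one-quarter theorem gives
$$\frac{d^{-C}r_{m'}}{|(F^{\tau_{m'}-\tau_m})'(y_m)|}\le4|y_m|\lesssim r_m,$$
so $\lambda_{m'}\le d^C\lambda_m$. Pulling back to $x$ instead gives $\lambda_m\le d^Cr_n$.

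(b) The corresponding points $\chi_m(z_m)$ lie in $B(x,L^Cs)$. If there are more of them than a suitable power of $L$, we can find two indices $m'\le m-2N$ of the same type with
$$|\chi_m(z_m)-\chi_{m'}(z_{m'})|\le s/100.$$
The disc $G=B(\chi_m(z_m),s/10)$ then lies in both $\chi_m(\Delta_m)$ and $\chi_{m'}(\Delta_{m'})$. If $k,k'$ are the orders of the two branches, both $F^k$ and $F^{k'}$ are injective on $G$.

By the one-quarter theorem, $F^k(G)$ contains a disc about $z_m$ of radius $\gtrsim\mu|z_m|=L^3|z_m|/d$. So it contains both $z_m$ and $\zeta z_m$. These points lie in $U_0$ and have the same image under $F$. Hence $k'\le k$. The same argument at $z_{m'}$ gives $k\le k'$. It follows that $z_m\in\Delta_{m'}$ and that $\chi_m=\chi_{m'}$ near $z_m$.

For type I this is impossible, because $z_m\in V_m\subset V_{m'+2}$.

For type II, $(\star_{m'})$ shows that the germ of $\chi_m$ at $z_m$ extends to a branch on $V_{m'+N}\supset V_{m-1}$. This germ begins with $h_j$, where $j\in\{m,m+1\}$. So $h_j$ extends holomorphically to $V_{j-1}$. That is impossible, because its $d$-th power $\psi_{j-1}$ has a simple zero there. $\square$

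## 6. The area estimate

A *trap of level $i$* is a set $\phi(\frac1{100}V_i)$, where $\phi$ is a branch of order at least one defined on all of $V_i$.

We use half-open dyadic squares $Q\subset\mathbb C$. We write $\operatorname{side}Q$ for the side length, and $3Q$ for the concentric square three times as large. Let $H_m(Q)$ be the set of points $p$ such that $B(p,d^{-2}\operatorname{side}Q)$ lies in a trap of level at least $m$ that is contained in $3Q$.

Call $Q$ *$m$-good* if $|H_m(Q)|\ge L^{-C_1}|Q|$, where the absolute constant $C_1$ is fixed by the next lemma. An $m$-good square is $m'$-good for all $m'\le m$.

**Lemma 6.1.** *In the setting of Lemma 5.1, $x$ lies in an $m$-good square of side $d^{O(1)}s_m$.*

*Proof.* We drop the index $m$ from $\Delta,z,\delta,\chi,s$. Call the points $\zeta^pa_i$, with $i\ge m$, $i\equiv2\pmod4$ and $0\le p<d$, *marked*. They lie on circles whose logarithmic radii are spaced between $4\mu$ and $12\mu$ apart.

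We first find a disc $\hat\Delta=B(\hat z,\hat\delta)$ and a branch $\hat\chi$ on it such that
$$\hat\delta\asymp\delta,\qquad|\hat z|\asymp|z|,\qquad\hat\delta|\hat\chi'(\hat z)|\asymp s,\qquad|\hat\chi(\hat z)-\chi(z)|\lesssim s,$$
and such that $B(\hat z,\hat\delta/4)$ contains $\gtrsim\delta^2d/(\mu|z|^2)$ marked points.

If $\delta\ge1000\mu|z|$, then $\Delta$ and $\chi$ themselves work. Otherwise $\delta\asymp\mu|z|$. Near $z$, the set $P$ is covered by discs of radius $O(\mu|z|/L)$ at mutual distances $\gtrsim\mu|z|$. So some point of $B(z,\delta/2)$ can be joined to a marked point $\hat z$ by a path of length $\lesssim\mu|z|$ that stays at distance $\gtrsim\mu|z|$ from $P$. Continue $\chi$ along this path to a disc about $\hat z$ of radius $\asymp\mu|z|$. Boundedly many applications of Koebe's theorem give the required estimates.

The maps $\zeta^ph_i$ are inverse branches of $g_{i-1}$ on $V_i$. Their images lie in $\zeta^pB_i^-$. They are pairwise disjoint: for equal $i$ because $\psi_{i-1}$ is injective and zero-free on $V_i$, and for different $i$ because they lie in disjoint annuli.

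Thus the marked points in $B(\hat z,\hat\delta/4)$ give disjoint traps $\hat\chi(\zeta^ph_i(\frac1{100}V_i))$, all inside $B(x,L^Cs)$. By (2.4), each contains a disc of radius $\gtrsim s|z|/(\delta d)\ge s/d$. The total area of these discs is
$$\gtrsim\frac{\delta^2d}{\mu|z|^2}\Big(\frac{s|z|}{\delta d}\Big)^2=\frac{s^2}{L^3}.$$
Take the dyadic square $Q\ni x$ with side in $[L^Cs,2L^Cs)$. The concentric discs of half the radius lie in $H_m(Q)$. $\square$

**Proposition 6.2.** *There is an integer $N'\le L^CN$ with the following property. Every $x\in E\cap V_n$ lies in dyadic squares $Q_1(x)\supsetneq Q_2(x)\supsetneq\cdots$ of side less than $r_n$, defined for all $i\ge1$ with $n-iN'\ge N$, such that $Q_i(x)$ is $(n-iN')$-good.*

*Proof.* Let $l_m=d^{O(1)}s_m$ be the side of the square given by Lemma 6.1. Suppose that $m'<m$ and $l_{m'}\ge l_m$. By Lemma 5.2(a), every multiple $m''$ of $N$ in $[m',m]$ has $s_{m''}=d^{O(1)}l_m$. These values occupy $O(L)$ dyadic scales. So Lemma 5.2(b) gives $m-m'<\Lambda$, where $\Lambda=N\lceil L^C\rceil$.

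Put $n_0=N\lfloor n/N\rfloor$. In the same way, $l_{m'}\ge r_n$ implies $n_0-m'<\Lambda$. Now take the squares corresponding to $m=n_0-i\Lambda$, and put $N'=2\Lambda$. $\square$

**Theorem 6.3.** *Put $\gamma=d^{1/3}$ and $\theta(r)=d\,(r/r_0)^\gamma$. For all $r>0$,*
$$|E\cap\mathbb D(r)|\le\theta(r)\,\pi r^2.$$

*Proof.* The sets $E_T=V_0\setminus F^{-T}(V_0)$ increase to $E$, and $E_0=\emptyset$. We prove the inequality for $E_T$ by induction on $T$. Assume it for $E_{T-1}$ and all $r$.

*Step 1: traps contain little of $E_T$.*

Let $R_m$ be the radius of $V_m$. For a dyadic square $Q$, let $Z_m(Q)$ be the union of the traps of level at least $m$ contained in $3Q$. We claim that
$$|E_T\cap Z_m(Q)|\lesssim\theta(R_m/2)\,|Q|.\tag{6.1}$$

By Koebe's theorem, a trap $\phi(\frac1{100}V_i)$ lies in the disc $B=B(\phi(0),|\phi'(0)|R_i/50)$, has diameter comparable to that of $B$, and $5B\subset\phi(\frac12V_i)$. Since $\phi$ has order at least one, $\phi^{-1}(E_T)\subset E_{T-1}$. Bounded distortion and the induction hypothesis give
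$$|E_T\cap5B|\lesssim\theta(R_i/2)|B|\le\theta(R_m/2)|B|.$$
The $5r$-covering lemma now gives (6.1).

*Step 2: packing.*

Given $Q$ and $m$, call a dyadic square $Q'\subsetneq Q$ *live* if it is $m$-good and not contained in $Z_m(Q)$. Suppose that $Q',Q''$ are live and $p\in H_m(Q')\cap H_m(Q'')$. If $\operatorname{side}Q''<\frac13d^{-2}\operatorname{side}Q'$, then
$$Q''\subset B(p,d^{-2}\operatorname{side}Q')\subset Z_m(Q),$$
which is a contradiction. So each point belongs to $H_m(Q')$ for only $O(L)$ live squares $Q'$. All these sets lie in $3Q$. Hence
$$\sum_{Q'\text{ live}}|Q'|\lesssim L^{C_1+1}|Q|.$$

Put $M=\lceil L^{C_1+2}\rceil$. The *$m$-successors* of $Q$ are the live squares that are contained in exactly $M$ live squares, counting themselves. They are pairwise disjoint, and their total area is at most $|Q|/10$.

*Step 3: iteration.*

We may assume $\theta(r)<1$, that is, $\log(r_0/r)>L/\gamma$. Let $n$ be the largest index with $r\le R_n$. Put
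$$m_i=n-iMN',\qquad i_*=\lfloor\gamma\log(r_0/r)\rfloor.$$
The key inequality between the scales is
$$3\mu MN'\le L^C\sqrt\mu\le\frac1{2\gamma}.$$
Together with $n\ge\log(r_0/r)/(3\mu)-1$, it gives
$$m_{i_*}\ge\frac{\log(r_0/r)}{6\mu}-1\ge N.$$
It also gives $R_{m_i}\le re^{i/\gamma}$ for $1\le i\le i_*$, so that
$$\theta(R_{m_i}/2)\le2^{-\gamma}e^i\,\theta(r).\tag{6.2}$$

Let $\mathcal Q_0$ consist of the four dyadic squares with a corner at $0$ and side in $[2r_n,4r_n)$. Let $\mathcal Q_i$ consist of the $m_i$-successors of the squares of $\mathcal Q_{i-1}$. The total area of $\mathcal Q_i$ is $\lesssim10^{-i}r^2$.

Let $x\in E\cap V_n$ and $1\le i\le i_*$. Suppose that some $Q\in\mathcal Q_{i-1}$ strictly contains $Q_{(i-1)M+1}(x)$, as is the case for $i=1$. If $x\notin Z_{m_i}(Q)$, then the $M$ squares $Q_{(i-1)M+1}(x),\dots,Q_{iM}(x)$ are all live. Hence some successor of $Q$ contains $Q_{iM}(x)$.

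It follows that either $x\in Z_{m_i}(Q)$ for some $i\le i_*$ and some $Q\in\mathcal Q_{i-1}$, or $x$ lies in a square of $\mathcal Q_{i_*}$. Note that $10^{-i_*}\le e(r/r_0)^\gamma=e\,\theta(r)/d$. By (6.1) and (6.2),
$$|E_T\cap\mathbb D(r)|\lesssim r^2\Big(\sum_{i\ge1}10^{1-i}\,2^{-\gamma}e^i\theta(r)+10^{-i_*}\Big)\lesssim\Big(2^{-\gamma}+\frac1d\Big)\theta(r)\,r^2.$$
The implied constant is absolute. So for large $d$ this is at most $\theta(r)\pi r^2$, which completes the induction. $\square$

## 7. Proofs of Theorems A, B and C

Let $K(f)$ be the filled Julia set of $f$.

**Area.** Both branches of $F$ are iterates of $f$, so $K_F\subset K(f)$. Apply Theorem 6.3 with $r=r_0e^{-2L/\gamma}$, for which $\theta(r)=1/d$. Since $r_0=1-O(\mu)$,
$$|K(f)|\ge|K_F|\ge\pi-O(Ld^{-1/3})\ge\pi-d^{-1/4}.\tag{7.1}$$

**The critical orbit.** The orbit of $0$ under $f$ contains the points $v_j\to0$. So $0$ is recurrent and not periodic, and
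$$\omega(0)=\bigcup_{k=0}^{2k_0}f^k(P).$$
By Lemma 3.1(c), this is a finite union of totally disconnected compact sets, and every orbit in it accumulates at $0$. Hence it is a minimal Cantor set. In particular, it contains no periodic point.

In the case of Theorem B, the other critical points lie on the circle $|z|^d=50$. On this circle $|f|\ge23$, and $|f(z)|\ge2|z|$ whenever $|z|\ge2$. So the whole circle escapes to infinity.

**All cycles are repelling.** The closure of the critical orbits contains every attracting, parabolic or Cremer cycle, and the boundary of every Siegel disc (see [Mc, Chapter 3]). So $f$ has none of these in $\mathbb C$. By Sullivan's theorem and the classification of Fatou components, $K(f)=J(f)$. Thus (7.1) is the area bound in Theorems A and B.

**Return times.** We have $f^{\hat S_j}(0)=v_j$, where
$$\hat S_{-1}=k_0,\qquad\hat S_0=2k_0+1,\qquad\hat S_{j+1}=\hat S_j+b_j\hat S_{j-1}.$$
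Each $b_j\ge2$ is a power of two. By induction, $\hat S_j$ is odd and $\gcd(\hat S_j,\hat S_{j-1})=1$ for all $j\ge0$. This has the following consequence.

> $(*)$ Let $X\ni0$ be compact, with $f^k(X)\subset X$ and $0\notin f^i(X)$ for $0<i<k$. Then $k=1$.

Indeed, since $v_j\to0$, the integer $k$ divides $\hat S_j$ for all large $j$.

**Proof of Theorem A.** Suppose that $f^k$ has a polynomial-like restriction of degree $d$ around $0$, with connected filled Julia set $X$. Its only critical point is $0$, with local degree $d$. Hence $0\notin f^i(X)$ for $0<i<k$, and $(*)$ gives $k=1$. So $f$ is not renormalizable.

The Julia set is connected because the critical orbit is bounded. Kahn and Lyubich [KL] proved that a connected unicritical Julia set is locally connected if the map is at most finitely renormalizable and all its cycles are repelling. This completes the proof. $\square$

**Proof of Theorem B.** Qiu–Yin [QY] and Kozlovski–van Strien [KS] proved that the filled Julia set of a polynomial is a Cantor set if none of its components that contain a critical point is periodic. Here the only such component is that of $0$. If it were periodic, it would be fixed by $(*)$, and so it would contain $c$. But $|c|^d>50$ by Lemma 2.3, so the escaping circle $|z|^d=50$ separates $0$ from $c$. Hence $J(f)$ is a Cantor set.

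For the last assertion, note that $F:U_0\cup W_0\to V_0$ is a generalized polynomial-like map of total degree $d+1$. By the straightening theorem for such maps ([DH]; see [L1, LM]), $F$ is quasiconformally conjugate near $K_F$ to a polynomial of degree $d+1$ near its filled Julia set. That polynomial has exactly one non-escaping critical point.

The component of $0$ in $K_F$ is not periodic. Indeed, consecutive $S_j$ are coprime, so the proof of $(*)$ applies to $F$, and $F(0)\in W_0$ excludes period one. So the Julia set of the polynomial is a Cantor set. It has positive area by (7.1), since quasiconformal maps and their inverses preserve null sets. $\square$

**Proof of Theorem C.** We have shown that $\omega(0)$ is a minimal Cantor set. By a theorem of Lyubich (see [Mc, Theorem 3.9]), if the Julia set is not the whole sphere, then almost every orbit in it converges to the closure of the critical orbits. The escaping critical orbits stay away from $J(f)$. So $\omega(z)\subset\omega(0)$ for almost every $z\in J(f)$, and equality follows from minimality.

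On the other hand, $f$ is topologically transitive on $J(f)$, so a residual set of points has dense orbit in $J(f)$. Finally, $J(f)\ne\omega(0)$ because $J(f)$ contains periodic points. $\square$

## References

[AL] A. Avila, M. Lyubich, *Lebesgue measure of Feigenbaum Julia sets*, Ann. of Math. 195 (2022), 1–88.

[BC] X. Buff, A. Chéritat, *Quadratic Julia sets with positive area*, Ann. of Math. 176 (2012), 673–746.

[BH] B. Branner, J. H. Hubbard, *The iteration of cubic polynomials. Part II: Patterns and parapatterns*, Acta Math. 169 (1992), 229–325.

[BKNS] H. Bruin, G. Keller, T. Nowicki, S. van Strien, *Wild Cantor attractors exist*, Ann. of Math. 143 (1996), 97–130.

[DH] A. Douady, J. H. Hubbard, *On the dynamics of polynomial-like mappings*, Ann. Sci. École Norm. Sup. 18 (1985), 287–343.

[DL] D. Dudko, M. Lyubich, *Local connectivity of the Mandelbrot set at some satellite parameters of bounded type*, Geom. Funct. Anal. 33 (2023).

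[GM] J. Garnett, D. Marshall, *Harmonic Measure*, Cambridge Univ. Press, 2005.

[KL] J. Kahn, M. Lyubich, *Local connectivity of Julia sets for unicritical polynomials*, Ann. of Math. 170 (2009), 413–426.

[KR] P. Koskela, S. Rohde, *Hausdorff dimension and mean porosity*, Math. Ann. 309 (1997), 593–609.

[KS] O. Kozlovski, S. van Strien, *Local connectivity and quasi-conformal rigidity of non-renormalizable polynomials*, Proc. London Math. Soc. 99 (2009), 275–296.

[Li] W. R. Lim, *Wandering continua, renormalization, and Lebesgue measure on Julia sets*, arXiv:2611.05949.

[L1] M. Lyubich, *On the Lebesgue measure of the Julia set of a quadratic polynomial*, arXiv:math/9201285.

[L2] M. Lyubich, *Combinatorics, geometry and attractors of quasi-quadratic maps*, Ann. of Math. 140 (1994), 347–404.

[L3] M. Lyubich, *Note on the geometry of generalized parabolic towers*, arXiv preprint, 2002.

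[LM] M. Lyubich, J. Milnor, *The Fibonacci unimodal map*, J. Amer. Math. Soc. 6 (1993), 425–457.

[Mc] C. McMullen, *Complex Dynamics and Renormalization*, Ann. of Math. Studies 135, Princeton, 1994.

[Mi] J. Milnor, *On the concept of attractor*, Comm. Math. Phys. 99 (1985), 177–195.

[NS] T. Nowicki, S. van Strien, *Polynomial maps with a Julia set of positive measure*, arXiv:math/9402215 (with an editor's note on the gap).

[P] L. Pathirana, *Cantor Julia sets of positive area in non-autonomous dynamics*, arXiv:2611.21499.

[QQ] J. Qiao, H. Qu, *Area of Julia sets of non-renormalizable cubic polynomials*, arXiv:2004.08088.

[QY] W. Qiu, Y. Yin, *Proof of the Branner–Hubbard conjecture on Cantor Julia sets*, Sci. China Ser. A 52 (2009), 45–65.

[Sh] M. Shishikura, *Topological, geometric and complex analytic properties of Julia sets*, Proc. ICM Zürich 1994, Birkhäuser, 1995.

[Y1] F. Yang, *Cantor Julia sets with Hausdorff dimension two*, arXiv:1802.01063.

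[Y2] F. Yang, *Rational maps with smooth degenerate Herman rings*, Adv. Math. (2024).

[Z] R. Zhang, *Zero area of quartic Fibonacci Julia sets*, arXiv:2611.18993.
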